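\documentclass[12pt]{amsart}
\usepackage{amssymb, a4wide, hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\xx}{\mathfrak{x}}
\newcommand{\yy}{\mathfrak{y}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
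\newcommand{\CT}{\operatorname{CT}}
\newcommand{\triv}{\mathbf{1}}
\newcommand{\bs}{\backslash}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\sprod}[2]{\left\langle#1,#2\right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Gross--Prasad periods for general spin groups]{On central $L$-values and Gross--Prasad periods for general spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove, in every rank and for every central character, the implication from central values to periods in the global Gan--Gross--Prasad conjecture for $\GSpin_{k+1}\times\GSpin_k$. Given two elliptic tempered parameters whose Rankin--Selberg $L$-function does not vanish at the center, we construct a pair of cuspidal representations with these parameters and a non-zero period. Both representations are obtained from Fourier coefficients of residual Eisenstein series. The proof uses neither the trace formula nor an endoscopic classification.
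\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with adele ring $\A$. For a reductive group $G$ over $F$ and a subgroup $H$, the integrals of cusp forms on $G(\A)$ over $H(F)\bs H(\A)$ are often governed by special values of $L$-functions. A basic example is the conjecture of Gross and Prasad \cite{GP} for $\SO_{k+1}\times\SO_k$, extended to all classical groups in \cite{GGP}. It predicts that a central Rankin--Selberg value is non-zero exactly when some pair of cuspidal representations with the given parameters, on some pair of inner forms, has a non-zero period over the smaller group. For unitary groups this is now a theorem, proved by comparing relative trace formulas \cite{Zh,BLZZ,BCZ}.

The parameters of orthogonal groups are self-dual. Many representations of arithmetic interest, beginning with modular forms of odd weight, are self-dual only up to a character which is not a square. They belong to general spin groups. The conjecture for $\GSpin_{k+1}\times\GSpin_k$ was formulated, in a refined form, by Emory \cite{Em}. In this work we establish the implication from $L$-values to periods for these groups. We first describe the setting.

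Fix a unitary Hecke character $\omega$, an integer $n\ge1$, and $m\in\{2n,2n+2\}$. Let
\[
\tau=\tau_1\boxplus\dots\boxplus\tau_p\quad\text{on }\GL_{2n}(\A),\qquad
\rho=\rho_1\boxplus\dots\boxplus\rho_q\quad\text{on }\GL_m(\A)
\]
be isobaric sums of distinct unitary cuspidal representations. We assume that every $L^S(s,\tau_i,\wedge^2\otimes\omega^{-1})$ and every $L^S(s,\rho_l,\Sym^2\otimes\omega^{-1})$ has a pole at $s=1$. These are the elliptic generic parameters with similitude character $\omega$ for $\GSpin_{2n+1}$ and $\GSpin_m$.

By a \emph{Gross--Prasad pair with parameter $(\tau,\rho)$} we mean the following data:
\begin{itemize}
\item quadratic spaces $V$ and $W$ over $F$ of dimensions $2n+1$ and $m$, one of which is a non-degenerate hyperplane in the other;
\item irreducible cuspidal automorphic representations $\pi$ of $\GSpin(V)(\A)$ and $\sigma$ of $\GSpin(W)(\A)$ on which the central subgroup $Z=\GL_1$ acts by $\omega$, and whose Satake parameters are those of $\tau$ and $\rho$ at almost all places.
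\end{itemize}
If $H$ is the smaller of the two groups, the period of the pair is
\[
\mathcal{P}(\phi,\phi')=\int_{Z(\A)H(F)\bs H(\A)}\phi(h)\overline{\phi'(h)}\,dh,\qquad \phi\in\pi,\ \phi'\in\sigma.
\]
We consider the condition
\begin{equation}\label{eq hyp}
L^S(\tfrac12,\tau\times\rho^\vee)\ne0\quad\text{for every finite set of places }S.
\end{equation}
It says that $L(\frac12,\tau\times\rho^\vee)\ne0$ and that no local factor has a pole at $\frac12$. The conjecture is usually stated for tempered parameters. For those, and whenever all local exponents are smaller than $\frac14$ in absolute value, \eqref{eq hyp} is just the non-vanishing of the central value.

\begin{theorem}\label{thm main}
\begin{enumerate}
\item\label{part exist} If \eqref{eq hyp} holds, then there is a Gross--Prasad pair with parameter $(\tau,\rho)$ whose period is not identically zero.
\item\label{part conv} Suppose that a Gross--Prasad pair with parameter $(\tau,\rho)$ has a non-zero period, and that its member on the larger group is tempered. Then \eqref{eq hyp} holds.
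\end{enumerate}
\end{theorem}

Part \eqref{part exist} is the main result. It is the conjectured implication in its form for near equivalence classes. We do not determine the ramified components of $\pi$ and $\sigma$, and we do not prove the refined formula of \cite{Em}.

We recall the earlier work. For $k=2,3$ the problem concerns toric and trilinear periods on quaternion algebras, treated by Waldspurger \cite{Wa} and by Harris and Kudla \cite{HK}. Emory uses exceptional isomorphisms to prove her conjecture for $k=2,3$ and in some cases for $k=4$. Yan proves the implication from periods to $L$-values for generic representations of quasi-split general spin groups \cite{Y2}, extending work on orthogonal groups in \cite{GJR,JZ}. Part \eqref{part conv} is a short variant of that argument. In the other direction, Yan treats the pair $(\GSpin_{2n+1},\GSpin_2)$ by twisted descent \cite{Y3}. For $\omega=1$, Jiang and Zhang \cite{JZ} deduce this direction from the endoscopic classification and a conjecture on Fourier coefficients of residual representations. Mao and Wan \cite{MaW} have recently proved the fundamental lemma for a relative trace formula aimed at the orthogonal case.

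The first difficulty in part \eqref{part exist} is the existence of $\pi$ and $\sigma$. They need not be generic and the groups need not be quasi-split, so the descent of \cite{GRS,HS} does not produce them. We construct the spaces, the representations and the period together. Write $\eta[b]=\oplus_{i=0}^{b-1}\eta\abs{\cdot}^{\frac{b-1}2-i}$ and let $N$ be large. There are three steps.
\begin{itemize}
\item We form multi-residues $\X$ and $\Y$ of Eisenstein series, with parameters
\[
\tau[2N+1]\oplus\tau\qquad\text{and}\qquad\tau[2N+1]\oplus\tau\oplus\rho[2].
\]
A descent $\D\Y$ of $\Y$ has parameter $\tau[2N]\oplus\rho$. Condition \eqref{eq hyp} makes it non-zero.
\item We take the residues in stages, leaving the variable of $\rho$ for last. This shows that a period which vanishes on a certain Bessel coefficient of $\X$ also vanishes on $\D\Y$.
\item We remove the long blocks $\tau[2N+1]$ and $\tau[2N]$ by the Fourier coefficients attached to the partitions $[(2n+1)^c,1,\dots,1]$, with $c=2n+1$ and $c=m$. On the stabilizer $\GSpin_c$ these coefficients are cusp forms with parameters $\tau$ and $\rho$. The second step then gives a non-zero period.
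\end{itemize}

The third step is modelled on the theory of singular automorphic forms of Howe and Li \cite{Li}, where the long block is attached to a character, and on its use by Gan and Ichino \cite{GI}. Coefficients of this shape were proposed as kernels for endoscopic transfer by Ginzburg \cite{Gi} and Jiang \cite{Ji}. We compare Fourier coefficients by the exchange of roots of \cite{GRS}, arranged in one-parameter families as in \cite{GGS}. Our non-vanishing argument adds a computation of exponents to the raising of orbits in \cite{JLS}.

Section~\ref{sec notation} sets up notation and the relations among Fourier coefficients that we need. Section~\ref{sec local} computes twisted Jacquet modules of degenerate principal series. Section~\ref{sec coeff} gives criteria for cuspidality and for non-vanishing. We construct $\X$ and $\Y$ in Section~\ref{sec res} and extract cusp forms from them in Section~\ref{sec cusp}. Theorem~\ref{thm main} is proved in Section~\ref{sec periods}.

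\section{Notation and preliminaries}\label{sec notation}

\subsection{Groups and parameters}
Quadratic spaces are non-degenerate. Write $G(\V)=\GSpin(\V)$. It is an extension of $\SO(\V)$ by $Z$, and the projection is surjective on rational points. Unipotent subgroups of $\SO(\V)$, and homomorphisms from $\SL_d$ to $\SO(\V)$, lift uniquely to $G(\V)$. We put $[H]=H(F)\bs H(\A)$ for a unipotent group and $[H]=Z(\A)H(F)\bs H(\A)$ for a general spin group.

Let $P_d$ be the stabilizer of an isotropic subspace of dimension $d$, and $\CT_d$ the constant term along $P_d$. We identify its Levi subgroup with $\GL_d\times G(\V_1)$ as in \cite{AS}, and denote normalized induction by $\times$ and $\rtimes$. Satake parameters are taken in the standard representation of the $L$-group. If $x$ has central character $\omega$, the parameter of $\eta\rtimes x$ is the sum of $\eta\oplus\omega\eta^\vee$ and the parameter of $x$.

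After a twist by a unitary character of the spinor norm, we may assume that $\omega$ is trivial on $\R_{>0}\subseteq\A^\times$. The same then holds for the central characters of the $\tau_i$ and $\rho_l$. We use the following facts about these $p+q$ representations $\eta$ \cite{JS,Sh1,Sh2}.
\begin{itemize}
\item They are pairwise non-isomorphic and satisfy $\eta\simeq\omega\eta^\vee$.
\item Their local components are generic, with exponents in $(-\frac12,\frac12)$.
\item The function $L^S(s,\eta\times\eta'^\vee)$ is holomorphic and non-zero for $\operatorname{Re}s\ge1$, except for a simple pole at $s=1$ when $\eta=\eta'$. That pole belongs to exactly one of the two twisted square $L$-functions. The other is finite and non-zero at $1$.
\end{itemize}

A finite place $v$ is \emph{good} if it lies outside a finite set $S$, fixed in \S\ref{ss setup}, beyond which all data are unramified. At a good place we twist by an unramified square root of $\omega_v^{-1}$, composed with the spinor norm, and work with special orthogonal groups. After this twist each $\tau_{i,v}$ has a parameter of the form $\oplus(\chi\oplus\chi^{-1})$, because its determinant is trivial \cite{HS}. Each partial sum of the $\rho_{l,v}$ has parameter $\oplus(\mu\oplus\mu^{-1})$ plus at most two distinct characters of order at most two.

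\subsection{Fourier coefficients}
A \emph{module} on $G(\V)$ is a space of smooth functions of uniform moderate growth on $G(\V)(F)\bs G(\V)(\A)$, on which $Z(\A)$ acts by $\omega$, and which is stable under right translation. Fix a non-trivial character $\psi$ of $F\bs\A$. Let $\g=\so(\V)=\wedge^2\V$, with its trace form. Suppose that $\uu$ is the Lie algebra of a unipotent $F$-subgroup $U$ and that $f\in\g(F)$ is orthogonal to $[\uu,\uu]$. Set $\psi_f(u)=\psi(\sprod f{\log u})$ and
\[
\F_{\uu,f}\phi(g)=\int_{[U]}\phi(ug)\psi_f^{-1}(u)\,du.
\]

Let $H$ be a unipotent or general spin subgroup that normalizes $(U,\psi_f)$. Let $\beta$ be a rapidly decreasing automorphic function on $H(\A)$, with central character $\omega$ in the second case. We say that $\F_{\uu,f}$ \emph{vanishes against $\beta$} on a module $\M$ if
\[
\int_{[H]}\F_{\uu,f}\phi(h)\overline{\beta(h)}\,dh=0\qquad\text{for all }\phi\in\M.
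\]
Two coefficients are \emph{$H$-equivalent} on $\M$ if they vanish against the same functions $\beta$. For $H=1$ this means that both or neither vanish on $\M$.

The next lemma is the exchange of roots (see \cite[Lemma 7.1]{GRS}).

\begin{lemma}\label{lem exchange}
Let $\mathfrak a=\cc\oplus\xx\oplus\yy$ be the Lie algebra of a unipotent subgroup, with $[\mathfrak a,\mathfrak a]\subseteq\cc$. Assume that $f$ is orthogonal to $\xx$, $\yy$ and $[\mathfrak a,\cc]$. Assume also that $\sprod f{[\cdot,\cdot]}$ is non-degenerate on $\xx\oplus\yy$, with $\xx$ and $\yy$ isotropic. Then
\begin{equation}\label{eq exchange}
\F_{\cc+\xx,f}\phi(g)=\int_{\xx(\A)}\F_{\cc+\yy,f}\phi(\exp(x)g)\,dx.
\end{equation}
If $H$ fixes $f$, normalizes $\cc,\xx,\yy$ and preserves the measure on $\xx(\A)$, then the two coefficients are $H$-equivalent on every module.
\end{lemma}
\begin{proof}
The Fourier expansion along $\yy$ is
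\[
\F_{\cc,f}\phi(g)=\sum_{x\in\xx(F)}\F_{\cc+\yy,f}\phi(\exp(x)g).
\]
The sum of the absolute values is bounded in terms of finitely many derivatives of $\phi$, so it has moderate growth. Integration over $\xx(F)\bs\xx(\A)$ gives \eqref{eq exchange}. For $g\in H(\A)$, move $g$ to the left of $\exp(x)$ and apply Fubini's theorem. This gives one implication of the equivalence. The other follows by symmetry.
\end{proof}

\subsection{Deformation}\label{ss deform}
Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\g(F)$. Let $z\in\g(F)$ be a semisimple element with integer eigenvalues that commutes with the triple. We assume that $h$ has even weights on the centralizer of $z$. For $t>0$ let $\g^t_a$ be the $a$-eigenspace of $h+tz$, and put $\uu_t=\g^t_{>1}$. This algebra changes only at the finitely many \emph{critical} $t$ for which $\g^t_1\ne0$. At such a value
\[
\g^t_1=\yy\oplus\ww\oplus\xx.
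\]
Here $\yy$ is the part of negative $z$-weight, $\ww=\g^t_1\cap\g^f$, and $\xx$ is the part of positive $z$-weight of $\g_1^t\cap[e,\g]$. The space $\ww$ has positive $z$-weights and is the radical of $\sprod f{[\cdot,\cdot]}$ on $\g_1^t$.

Just before $t$ the algebra is $\uu_t+\yy$, and just after $t$ it is $\uu_t+\ww+\xx$. We pass from one coefficient to the next by averaging over $\ww$ and applying \eqref{eq exchange} with $\cc=\uu_t+\ww$. Write $\uu_0,\F_0$ for the algebra and coefficient at small $t>0$, and $\uu_\infty,\F_\infty$ for those at large $t$. Thus
\begin{equation}\label{eq easy}
\F_0=0\text{ on }\M\quad\Longrightarrow\quad\F_\infty=0\text{ on }\M.
\end{equation}

If $h$ has even weights on $\g$, we write $\F_f=\F_{\uu,f}$, where $\uu$ is the sum of the weight spaces of $h$ of weight at least $2$. We use the same notation for general linear groups. Then $\F_\infty$ is the constant term along the parabolic subgroup defined by $z$, followed by $\F_f$ on its Levi subgroup.

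\subsection{Rectangular coefficients}\label{ss rect}
Let $\Sy_r$ be the irreducible orthogonal $\mathfrak{sl}_2$-module of dimension $2r+1$, with the form normalized so that the zero weight line represents $1$. Suppose that
\[
\V=(C\otimes\Sy_r)\perp\V',
\]
where $C$ is a quadratic space of dimension $c$. Let $(e,h,f)$ act through $\Sy_r$, and set
\[
\B_{C,r}=\F_f.
\]
For $c=1$ this is a Bessel coefficient, and for $r=0$ there is no integration.

We grade $\V$ and $\g$ by $h/2$. Thus $\V_0=C\perp\V'$, and $\V_i\simeq C$ for $0<\abs i\le r$. The element $f$ has degree $-1$, and $\uu=\g_{\ge1}$. The group $G(\V')$ fixes $h$ and $f$. So does $G(C)$, imbedded diagonally in $\SL(C)^r\times G(\V_0)$. In particular, $\B_{C,r}$ carries modules on $G(\V)$ to modules on $G(\V')$ and to modules on $G(C)$.

For $X\in f+\uu^\perp=f+\g_{\ge0}$ and $u,u'\in\V_r$, comparison of degrees gives
\begin{equation}\label{eq moments}
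(X^ju,u')=0\quad(j<2r),\qquad (X^ru,X^ru')=(f^ru,f^ru').
\end{equation}
The last form is non-degenerate. Hence $X^{2r}$ is injective on $\V_r$.

The following lemma allows us to compute coefficients in stages.

\begin{lemma}\label{lem stages}
Put $\V^\circ=C\otimes\Sy_r$. Suppose that $\V'$ has a grading $\oplus_{\abs j\le r'}\V'_j$, with $\V_j'$ dual to $\V'_{-j}$. Let $f'\in\so(\V')$ have degree $-1$, and put $\uu'=\so(\V')_{\ge1}$. Let $\tilde\uu$ be the part of $\g$ of positive degree for the total grading of $\V^\circ\perp\V'$. Let $H$ be trivial, or a general spin group that acts on each $\V_i^\circ$ and $\V'_j$ through standard and trivial representations and fixes $f$ and $f'$.
\begin{enumerate}
\item If $r'\le r$, then $\F_{\uu',f'}\circ\B_{C,r}$ is $H$-equivalent to $\F_{\tilde\uu,f+f'}$.
\item If $r'=r+1$, then it is $H$-equivalent to $\F_{\uu^-,f+f'}$. Here $\uu^-$ is obtained from $\tilde\uu$ by omitting the summand $\V^\circ_{-r}\wedge\V'_{r'}$.
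\end{enumerate}
\end{lemma}
\begin{proof}
For $0<t\le1$ consider
\[
\cc_t=\so(\V^\circ)_{\ge1}\oplus\uu'\oplus\bigoplus_{i+tj>1/2}\V^\circ_i\wedge\V'_j.
\]
For small $t$ this algebra defines the composite coefficient, and $\cc_1=\tilde\uu$. Fix $t<1$. Let $\xx$ and $\yy$ be the sums of the $\V_i^\circ\wedge\V'_j$ with $i+tj=\frac12$ and with $j>0$ and $j<0$ respectively.

Take two mixed summands, with indices $(i,j)$ and $(i',j')$, on which $i+tj\ge\frac12$. Their bracket has a component in $\so(\V')$ only if $i+i'=0$. That component has degree $j+j'\ge1/t>1$, so it is orthogonal to $f'$. The bracket has a component in $\so(\V^\circ)$ only if $j+j'=0$. Its degree is $i+i'\ge1$, with equality only if both summands lie in $\xx\oplus\yy$.

Thus the bracket conditions of Lemma~\ref{lem exchange} hold, and the alternating form pairs the summands with indices $(i,j)$ and $(1-i,-j)$. This pairing is perfect unless $i=-r$. The equation $-r+tj=\frac12$ requires $j>r$. This proves the first part. In the second part the equation holds only for $j=r'$ and $t=1-\frac1{2r'}$. That is the last value at which $\cc_t$ changes. We carry out the last exchange without the exceptional summand, and arrive at $\uu^-$.
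\end{proof}

\section{Twisted Jacquet modules}\label{sec local}
In this section the base field is $p$-adic and the groups are special orthogonal. Let $J_{\uu,f}$ be the exact functor of $(U,\psi_f)$-coinvariants. We compute it on induced representations by the localization principle of \cite{BZ}: a union of $U$-orbits in the flag variety contributes nothing if each of its orbits contributes nothing.

\subsection{A vanishing result}
Write $\chi\langle d\rangle$ for the character $\chi\circ\det$ of $\GL_d$. Let $Q$ be a parabolic subgroup of $\SO(\V)$ with Levi subgroup $\prod_{i=1}^r\GL_{d_i}\times\SO(K)$, and let $\nn_Q$ be its nilradical. Let $x$ be a smooth representation of $\SO(K)$, and put
\begin{equation}\label{eq I}
I=\chi_1\langle d_1\rangle\times\dots\times\chi_r\langle d_r\rangle\rtimes x.
\end{equation}
A conjugate of $Q$ is the stabilizer of a self-dual flag $\V=L^0\supseteq\dots\supseteq L^{2r+1}=0$ with $L^r/L^{r+1}\simeq K$.

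\begin{lemma}\label{lem vanish}
Let $(\uu,f)$ define any Fourier coefficient. The orbit of a flag $L^\bullet$ contributes to $J_{\uu,f}(I)$ only if there is $X\in f+\uu^\perp$ such that
\begin{equation}\label{eq flag}
XL^j\subseteq L^{j+1}\quad(j\ne r),\qquad XL^r\subseteq L^r.
\end{equation}
Such an $X$ satisfies $\rank X^{2r}\le\dim K$. If $x$ is a character, we may also require $XL^r\subseteq L^{r+1}$, and then $X^{2r+1}=0$.
\end{lemma}
\begin{proof}
Take $Q$ to be the stabilizer of the flag. Let $Q_0$ be the kernel of $Q\to\SO(K)$, or let $Q_0=Q$ if $x$ is a character. The group $U\cap Q_0$ acts trivially on the fiber. The orbit can therefore contribute only if $f$ is orthogonal to $\uu\cap\qq_0$, that is, if $f\in\uu^\perp+\qq_0^\perp$. The space $\qq_0^\perp$ is $\nn_Q\oplus\so(K)$, or $\nn_Q$ in the second case. Finally, \eqref{eq flag} gives $X^r\V\subseteq L^r$ and $X^rL^{r+1}=0$. Hence $X^{2r}$ factors through $K$.
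\end{proof}

The same proof applies to general linear groups. A representation induced from a character of a parabolic subgroup with at most $a$ blocks has non-zero $J_{\uu,f}$ only if $X^a=0$ for some $X\in f+\uu^\perp$.

\subsection{Rectangular coefficients of degenerate principal series}
Let $J$ be the functor attached to $\B_{C,r}$. The integer $r$ is now the same as in \eqref{eq I}.

\begin{proposition}\label{prop jacquet}
\begin{enumerate}
\item\label{part sat} If $\dim K=c$, then $J(I)$ is a direct sum of at most two representations of $\SO(C)\times\SO(\V')$ of the form
\[
x'\otimes\bigl(\chi_1\langle d_1-c\rangle\times\dots\times\chi_r\langle d_r-c\rangle\rtimes\triv\bigr).
\]
Here $x'$ is the transport of $x$ by an isometry $K\simeq C$.
\item\label{part triv} If $c=1$ and $x$ is trivial, then $J(I)$ is a direct sum of at most two representations of $\SO(\V')$ of the form
\[
\chi_1\langle d_1-1\rangle\times\dots\times\chi_r\langle d_r-1\rangle\rtimes\triv_{\SO(K')},\qquad K\simeq C\perp K'.
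\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $L^\bullet$ and $X$ be as in Lemma~\ref{lem vanish}. We first show that
\[
X^j:\V_r\to L^j/L^{j+1}
\]
is injective for $j<r$. Suppose that $u\in\V_r$ and $X^ju\in L^{j+1}$. In case \eqref{part triv} we get $X^{2r}u=0$, so $u=0$. In case \eqref{part sat} we get $X^{r-1}u\in L^r$. By \eqref{eq moments}, $X^r\V_r$ maps onto $L^r/L^{r+1}$ and is orthogonal to $X^{r-1}u$. Hence $X^{r-1}u$ and $X^ru$ lie in $L^{r+1}$, and \eqref{eq moments} gives $u=0$.

For $j<r$ we have $\V_{\ge r-j}=\oplus_{i\le j}X^i\V_r$. It follows that $L^{j+1}\cap\V_{\ge r-j}=0$.

By the Bruhat decomposition, the $U$-orbit of $L^\bullet$ contains a unique graded flag. We replace $L^\bullet$ by it. Then $L^j$ contains $\V_{r-j},\dots,\V_1$ and $C$, for $0\le j\le r$, and it has no component of degree greater than $r-j$. Passing to orthogonal complements, we find that the isotropic members of the flag are
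\begin{equation}\label{eq graded}
\V_{-r}\oplus\dots\oplus\V_{-r+i-1}\oplus L'_i,\qquad 1\le i\le r.
\end{equation}
Here $L'_\bullet$ is an isotropic flag in $\V'$ with $\dim L'_i/L'_{i-1}=d_i-c$.

The flags \eqref{eq graded} form at most two $\SO(\V')$-orbits, and each is fixed by $\SO(C)$. Let $Q$ be the stabilizer of one of them. Then $f\in\nn_Q$, so $\psi_f$ is trivial on $U\cap Q$. That group also acts trivially on the fiber, since $K$ lies in degree zero. Integration over $(U\cap Q)\bs U$ therefore identifies the contribution of the $\SO(\V')$-orbit with a representation induced from the stabilizer $Q'$ of $L'_\bullet$. The group $\SO(C)$ acts with determinant one on all spaces involved. In case \eqref{part sat} it acts on the fiber by $x'$.

It remains to check that the induction from $Q'$ is normalized. Grade $\V'$ by the flag $L'_\bullet$, with degrees $-r\le a\le r$ and with $L'_1$ in degree $r$. Consider a central cocharacter of the Levi subgroup of $Q'$. Let $y_a$ be its total weight on the piece of degree $a$, so that $y_{-a}=-y_a$. Its exponent in $\delta_Q^{1/2}\delta_{Q'}^{-1/2}$ and its total weight on $\uu/(\uu\cap\qq)$ are
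\[
\frac c2\sum_a(a+r)y_a\qquad\text{and}\qquad c\sum_a\bigl(r-\max(a,0)\bigr)y_a.
\]
These add up to zero, as required.
\end{proof}

\subsection{Bessel coefficients and the open orbit}
Let $\dim C=1$ and $1\le d\le r$. Assume that $\V'$ has Witt index at least two. The $U$-orbit of the isotropic subspace $\V_{-r}\oplus\dots\oplus\V_{-r+d-1}$ is open in $P_d\bs\SO(\V)$ and stable under $\SO(\V')$. We call it the \emph{open orbit}.

\begin{lemma}\label{lem boundary}
Let $I=\mu_1\times\dots\times\mu_d\rtimes x$, where the $\mu_l$ are characters and $x$ is smooth. Let $I^\circ\subseteq I$ consist of the sections supported in the open orbit. Then $J(I)/J(I^\circ)$ has a filtration with $d$ steps. The $l$-th step is a subquotient of $\mu_l\abs{\cdot}^{1/2}\rtimes y_l$ for some smooth representation $y_l$.
\end{lemma}
\begin{proof}
This is a special case of the computation in \cite[Chapter 5]{GRS}. We include the argument. Take $d=1$. Each $U$-orbit of isotropic lines contains a line spanned by some $u\in\V_i$. The subgroup of $U$ generated by $u\wedge\V_{1-i}$ acts trivially on the fiber. The character $\psi_f$ is non-trivial on it unless $fu=0$. This leaves the open orbit and the isotropic lines in $\V'$.

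The lines in $\V'$ contribute a representation induced from the stabilizer of a line in $\SO(\V')$. The normalized action of $\GL_1$ is $\mu_1\abs{\cdot}^b$, where
\[
b=\tfrac12(\dim\V-2)-r-\tfrac12(\dim\V'-2)=\tfrac12.
\]
The open orbit contributes the Bessel module of $x$ with $r-1$ in place of $r$. The lemma follows by induction on $d$ and induction in stages.
\end{proof}

\section{Constant terms and non-vanishing of Fourier coefficients}\label{sec coeff}
We return to the number field. A module is \emph{of type $(r,c)$} at a good place $v$ if, as a representation of the local group, it is a subquotient of a direct sum of representations \eqref{eq I} with $\dim K=c$. If all the representations $x$ that occur are unramified principal series with parameter $\eta$, we say that the module has \emph{core} $\eta$. By Lemma~\ref{lem vanish}, a module $\M$ of type $(r,c)$ at $v$ has the following property:
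\begin{equation}\label{eq rank}
\F_{\uu,f}\ne0\text{ on }\M\quad\Longrightarrow\quad\rank X^{2r}\le c\ \text{ for some }X\in f+\uu^\perp(F_v).
\end{equation}

\subsection{Constant terms of rectangular coefficients}
Keep the notation of \S\ref{ss rect}, with $r\ge1$. Every element of the centralizer $\g^e$ has the form
\[
Y=y'+y''+\sum_{i=0}^{2r}y_i\otimes e^i,\qquad y'\in\so(\V'),\quad y''\in\V_r\wedge\V',\quad y_i\in\operatorname{End}(C).
\]

\begin{lemma}\label{lem slice}
If $X=f+Y$ satisfies $\rank X^{2r}\le c$, then $y''=0$ and each $y_i$ is a polynomial in $y_0$.
\end{lemma}
\begin{proof}
By \eqref{eq moments}, the image of $X^{2r}$ is $X^{2r}\V_r$. This space is therefore stable under $X$. The element $y''$ maps $\V_{-r}$ to $\V'$ and kills the other graded pieces of $C\otimes\Sy_r$. Hence $X^{2r}\V_r\subseteq C\otimes\Sy_r$, and for $u\in\V_r$ the $\V'$-component of $X^{2r+1}u$ is $y''f^{2r}u$. It follows that $y''=0$.

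Define $b_i\in\operatorname{End}(C)$ by requiring that $f^{2r}b_iu$ be the $\V_{-r}$-component of $X^{2r+i}u$. Stability gives $X^{2r+1}u=X^{2r}b_1u$, so $b_i=b_1^i$. On the other hand, expanding the power of $X$ gives
\[
b_{i+1}=\gamma_iy_i+(\text{a non-commutative polynomial in }y_0,\dots,y_{i-1}).
\]
The constant $\gamma_i$ is a sum of matrix coefficients of the operators $f^ae^if^{2r+i-a}$. In a standard basis of $\Sy_r$ they are non-negative, and the one with $a=i$ is positive. So $\gamma_i\ne0$. Since $b_1=\gamma_0y_0$, the lemma follows by induction on $i$.
\end{proof}

Let $z\in\so(C)\oplus\so(\V')$ be rational and semisimple, with eigenvalues $0,\pm1$ on $\V$. Let $\nn$ be the part of positive $z$-weight of $\so(C)\oplus\so(\V')$. Then $\F_{\uu+\nn,f}$ is a constant term of $\B_{C,r}$.

\begin{proposition}\label{prop tower}
Let $\M$ be of type $(r,c)$ at some place. Let $H$ be a unipotent subgroup that centralizes $e,h,f$ and $z$. Then $\F_{\uu+\nn,f}$ and $\F_\infty$ are $H$-equivalent on $\M$.
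\end{proposition}
\begin{proof}
We follow the algebras $\uu_t+\nn$ of \S\ref{ss deform}. At a critical value $t\le1$ we have $\ww\subseteq\nn$. Lemma~\ref{lem exchange} then applies with $\cc=\uu_t+\nn$, since $\nn$ centralizes $f$.

At a critical value $t>1$ we have $\nn\subseteq\uu_t$. Fourier expansion along $\ww$ gives
\[
\F_{\uu_t,f}=\sum_{f'}\F_{\uu_t+\ww,f+f'},
\]
where $f'$ runs over the rational points of $\g^e\cap\g^t_{-1}$. This space has negative $z$-weights. We claim that only $f'=0$ contributes on $\M$. Granting the claim, Lemma~\ref{lem exchange} applies with $\cc=\uu_t+\ww$, and the proposition follows.

Suppose that $f'$ contributes. By \eqref{eq rank} there is
\[
X\in f+f'+[f,\g^t_1]+\g^t_{>-1}\qquad\text{with}\qquad\rank X^{2r}\le c.
\]
Use $\g=\g^e\oplus[f,\g]$ and conjugate by $\exp(\g^t_a)$, for $a\ge1$ in increasing order. We may then assume that $X=f+Y$, where $Y\in\g^e\cap\g^t_{\ge-1}$ has component $f'$ in $\g^t_{-1}$. The components $y'$ and $y_0$ of $Y$ have $h$-weight zero. Since $t>1$, their $z$-weights are non-negative. By Lemma~\ref{lem slice}, all $z$-weights of $Y$ are non-negative. Hence $f'=0$.
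\end{proof}

\subsection{A non-vanishing criterion}\label{ss raise}
Let $\V=\V_1\perp(A\oplus A^*)$, where $A$ and $A^*$ are dual isotropic spaces of dimension $2n$. For an automorphic form $\phi$ on $G(\V)$ and $b\in\R$, define a form $\W_b\phi$ on $G(\V_1)$ as follows. Take the component of $\CT_{2n}\phi$ on which the positive real scalars of $\GL(A)$ have generalized eigencharacter $\delta_{P_{2n}}^{1/2}\abs{\det}^{-b}$. Apply the Whittaker integral on $\GL(A)$ and restrict to $G(\V_1)(\A)$.

\begin{proposition}\label{prop raise}
Let $f_1\in\so(\V_1)$ be nilpotent with odd Jordan blocks $a_1,a_2,\dots$, and put $\kappa=\sum_i\min(a_i,2n)$. Let $\M$ be a module of automorphic forms on which $\F_{f_1}\circ\W_b\ne0$.
\begin{enumerate}
\item\label{part persist} The coefficient $\F_{f_1}$, formed on $G(\V)$, is non-zero on $\M$.
\item\label{part raise} If $4nb\ne2n+\kappa$, then $\F_{f_1+f_2}\ne0$ on $\M$ for some rational $f_2\in\so(A\oplus A^*)$ of Jordan type $[2n+1,2n-1]$.
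\end{enumerate}
\end{proposition}
\begin{proof}
Let $z$ act by $1,-1,0$ on $A,A^*,\V_1$. Part \eqref{part persist} is \eqref{eq easy} for $f_1$ and $z$.

For part \eqref{part raise}, let $f=f_1+f_A$ with $f_A$ regular nilpotent in $\mathfrak{gl}(A)$. Apply \S\ref{ss deform} to $f$ and $z$. The element $z$ belongs to a triple $(e_0,z,f_0)$ commuting with $(e,h,f)$, for which $A\oplus A^*\simeq A\otimes F^2$.

Suppose first that $\F_0$ has a non-zero Fourier coefficient along $\exp(\A e_0)$ with a non-trivial character. That is, $\F_{\uu_0+Fe_0,\,f+\alpha f_0}\ne0$ on $\M$ for some $\alpha\in F^\times$. On $\g^f$ the $h$-weights are negative and odd in $z$-weight $1$. They are $0,-4,-8,\dots$ in $z$-weight $2$. So the only non-zero $\ww$ for $0<t\le1$ is $Fe_0$. For $t<1$ the element $f_0$ is orthogonal to $\g^t_{\ge2}$, to $[e_0,\g^t_{\ge1}]$, and to $\xx\oplus\yy$. Lemma~\ref{lem exchange} therefore applies to the algebras $\uu_t+Fe_0$ and the element $f+\alpha f_0$, until we reach $t=1$. The element $h+z$ has even weights and is neutral for $f+\alpha f_0$. This proves the assertion with $f_2=f_A+\alpha f_0$.

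Suppose instead that $\F_0\phi$ is left invariant under $\exp(\A e_0)$ for every $\phi\in\M$. The weight one space of $h$ on $\g$ is symplectic. It is the sum of two Lagrangians $\mathfrak l^\pm$ of $z$-weights $\pm1$, and $\mathfrak l^+\subseteq\uu_0$. Let $\Omega$ be the associated Weil representation of the metaplectic cover of the group $\SL_2(\A)$ attached to $(e_0,z,f_0)$. It acts on Schwartz functions $\Phi$ on $\mathfrak l^-(\A)$. The Fourier--Jacobi coefficient of $\phi$ against the theta series of $\Phi$ unfolds to
\[
\phi_\Phi(g)=\int_{\mathfrak l^-(\A)}\F_0\phi(\exp(y)g)\,\overline{\Omega(g)\Phi(y)}\,dy.
\]
This function is left invariant under $\SL_2(F)$ and under $\exp(\A e_0)$, hence also under $\exp(\A f_0)$. For $a\in\R_{>0}$ the torus element $z(a)$ is a product of elements of these two groups. So $\phi_\Phi$ takes the same value at a lift of $z(a)$ as at the identity, for all $\Phi$. The formula for the action of the torus in $\Omega$ gives
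\[
\F_0\phi(z(a)g)=\epsilon(a)\abs a^{\frac12\dim\mathfrak l^+}\F_0\phi(g),\qquad\phi\in\M,
\]
with $\abs{\epsilon(a)}=1$.

Write $\Delta(\mathfrak v)$ for the trace of $\operatorname{ad}z$ on $\mathfrak v$. The exponent above is $\frac12\Delta(\uu_0)$. At a critical value, \eqref{eq exchange} increases the exponent by $\Delta(\xx)$, while $\Delta(\uu_t)$ increases by $2\Delta(\xx)+\Delta(\ww)$. The spaces $\ww$ exhaust the part of positive $z$-weight of $\g^f$. That part has dimension $\kappa$ in weight $1$ and dimension $n$ in weight $2$. Hence $\F_\infty$ is an eigenfunctional of $z(a)$ with real exponent
\[
\tfrac12\Delta(\uu_\infty)-\tfrac12(2n+\kappa).
\]
By hypothesis it has a non-zero component with exponent $\frac12\Delta(\uu_\infty)-2nb$. Thus $4nb=2n+\kappa$, which was excluded.
\end{proof}

\section{Construction of residual representations}\label{sec res}
From here until \S\ref{ss converse} we assume \eqref{eq hyp}.

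\subsection{The setup}\label{ss setup}
The descent theorem provides a quasi-split space $W_0$ of dimension $m$ and a globally generic cuspidal representation $\sigma_0$ of $G(W_0)(\A)$, with central character $\omega$ and weak lift $\rho$. This is \cite{HS} if $\omega$ is not a square. If $\omega$ is a square, it follows from \cite[Chapter 3]{GRS} by twisting.

The generic character of $\sigma_0$ is defined by an isotropic flag of length $\frac m2-1$ and an anisotropic vector orthogonal to it. Let $C_0$ be a line that represents the negative of the norm of this vector. Then $C_0\perp W_0$ is split. Put $\ell=2n+\frac m2$. For $b\ge0$ let
\[
\V^{(b)}=(C_0\otimes\Sy_\ell)\perp W_0\perp\mathbb H^{2nb},
\]
where $\mathbb H$ is the hyperbolic plane. This is a split space of dimension $2m+4n(b+1)+1$. We write
\[
\D=\B_{C_0,\ell}
\]
on any space that contains $C_0\otimes\Sy_\ell$.

Fix an integer
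\begin{equation}\label{eq N}
N>2(2n+1)^2(n+1)^2.
\end{equation}
Put $\V=\V^{(N)}$ and $\V'=W_0\perp\mathbb H^{2nN}$. Let $S$ be a finite set of places that contains the archimedean and dyadic places, and outside which all of the above data are unramified.

\subsection{The multi-residues}
Let $E(\xi;s,t)$, with $s=(s_1,\dots,s_N)$, be the Eisenstein series on $G(\V)$ attached to a section $\xi$ of
\begin{equation}\label{eq induced}
\tau\abs{\cdot}^{s_N}\times\dots\times\tau\abs{\cdot}^{s_1}\times\rho\abs{\cdot}^t\times\tau\rtimes\omega.
\end{equation}
Here $\tau$ stands for $\tau_1\times\dots\times\tau_p$, and similarly for $\rho$, so that the inducing data are cuspidal. Let $E'(\xi';s)$ be the series obtained by omitting $\rho$. It lives on $G\bigl((C_0\otimes\Sy_{\ell-m})\perp\V'\bigr)$. Set $s^0=(1,\dots,N)$ and
\[
R(s)=(s_1-1)^{2p}\prod_{b=1}^{N-1}(s_{b+1}-s_b-1)^p.
\]
By a \emph{word} we mean a shuffle of the $p$ strings
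\[
(\tau_i\abs{\cdot}^{-N},\dots,\tau_i\abs{\cdot}^{-1},\tau_i)
\]
and the $q$ letters $\rho_l\abs{\cdot}^{-1/2}$. In the case of $E'$ the last $q$ letters are absent.

We analyze the multi-residues through their rank one factors, as is done for symplectic groups in \cite[\S\S4--5]{FGO}.

\begin{lemma}\label{lem residue}
The function $(t-\frac12)^qR(s)E(\xi;s,t)$ is holomorphic at $(s^0,\frac12)$, and $R(s)E'(\xi';s)$ is holomorphic at $s^0$. The cuspidal components of their values are attached to words. These values are square integrable.
\end{lemma}
\begin{proof}
Let the exponents of all the cuspidal blocks vary independently near the given point $\lambda_0$, which is dominant. The cuspidal constant terms are sums of intertwining operators $M(w,\lambda)$. Each is a product of rank one operators, one for every positive reduced root inverted by $w$. They are of two kinds.

An operator for $\eta\abs{\cdot}^a\times\eta'\abs{\cdot}^{a'}$ on a general linear group is holomorphic for $\operatorname{Re}(a-a')\ge0$, except for a simple pole at $a-a'=1$ when $\eta\simeq\eta'$ \cite{MW1}.

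An operator for $\eta\abs{\cdot}^a\rtimes\omega$ is holomorphic at $a=0$ and has at most a simple pole at $a=\frac12$ \cite[IV.1.11]{MW2}. It is holomorphic at $a\ge1$. Indeed, the local integrals converge there, and so does the Euler product $L^S(2a,\eta,\Sym^2\otimes\omega^{-1})$, by the bound of \cite{LRS}.

Let $\varepsilon_{i,b}$ be the coordinate of the block $\tau_i$ with exponent $b$, for $0\le b\le N$. Let $\varepsilon_l$ be the coordinate of $\rho_l$. The only roots that can give a pole at $\lambda_0$ are
\[
\varepsilon_{i,b+1}-\varepsilon_{i,b}\quad(1\le b<N),\qquad\varepsilon_{i,1}\pm\varepsilon_{i,0},\qquad\varepsilon_l.
\]
Multiply by the product of the corresponding linear forms. This makes every $M(w,\lambda)$ holomorphic at $\lambda_0$, and therefore also the Eisenstein series \cite[I.4.10, IV.1.9]{MW2}. On our subspace of parameters the product is $(t-\frac12)^qR(s)$.

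The term of $w$ vanishes at $\lambda_0$ unless $w$ inverts all of the listed roots. If $w$ inverts both $\varepsilon_{i,1}\pm\varepsilon_{i,0}$, then it changes the sign of the block $(i,1)$ and places it before the block $(i,0)$. By induction on $b$, it changes the sign of $(i,b+1)$ and places it before $(i,b)$. It also changes the sign of each $\rho_l$. So the resulting cuspidal datum is a word. The exponents in a word are non-positive and the first is negative. Square integrability follows from \cite[I.4.11]{MW2}. The proof for $E'$ is the same.
\end{proof}

Denote the value of the first function by $Y(\xi)$. Let $\Y$ be the module generated by the $Y(\xi)$, where $\xi$ is finite under a maximal compact subgroup and spherical outside $S$. Define $\X$ in the same way from $E'$. We regard $\D\Y$ as a module on $G(\V')$.

\begin{corollary}\label{cor type}
Let $v$ be a good place.
\begin{enumerate}
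\item The module $\X$ is of type $(n,2n+1)$ at $v$, with core $\tau_v$.
\item If $W_0$ splits at $v$, then $\Y$ is of type $(\ell,1)$ at $v$.
\item The module $\D\Y$ is of type $(n,m)$ at $v$, with core $\rho_v$. The induced representations in this description have parameter $\tau_v[2N]\oplus\rho_v$.
\end{enumerate}
\end{corollary}
\begin{proof}
A unitarizable representation generated by a spherical Hecke eigenvector is irreducible. Hence $\X$ and $\Y$ are, at $v$, sums of copies of the irreducible spherical representations with parameters $\tau_v[2N+1]\oplus\tau_v$ and $\tau_v[2N+1]\oplus\tau_v\oplus\rho_v[2]$.

Write $\tau_v=\oplus_{i\le n}(\chi_i\oplus\chi_i^{-1})$. The first representation is a subquotient of $\prod_i\chi_i\langle2N+1\rangle\rtimes x$, where $x$ is a principal series with parameter $\tau_v$. If $W_0$ splits at $v$, the second is a subquotient of
\[
\prod_{i\le n}\chi_i\langle2N+1\rangle\times\prod_{i\le n}\chi_i\times\prod_{l\le m/2}\mu_l\langle2\rangle\rtimes\triv_{\SO_1}.
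\]
Otherwise $\rho_v=\oplus_{l<m/2}(\mu_l\oplus\mu_l^{-1})\oplus1\oplus\epsilon$, with $\epsilon$ the unramified quadratic character. In that case we replace the last factor by $\epsilon\abs{\cdot}^{1/2}\rtimes\triv_{\SO_3}$. In both cases there are $\ell$ general linear blocks.

Proposition~\ref{prop jacquet}\eqref{part triv} shortens each block by one. The result is $\prod_i\chi_i\langle2N\rangle\rtimes x'$, where $x'$ is a principal series with parameter $\rho_v$. In the non-split case $K'$ is the anisotropic kernel of $W_0$ at $v$, and $\triv_{\SO(K')}$ has parameter $1\oplus\epsilon$.
\end{proof}

\subsection{Non-vanishing of the descent}
Condition \eqref{eq hyp} enters both of the following lemmas. In their proofs we use smooth sections, on which Eisenstein series and their residues depend continuously \cite{La}.

Let $Y^0(\xi_0)$ be the value at $t=\frac12$ of $(t-\frac12)^q$ times the Eisenstein series on $G(\V^{(0)})$ attached to $\rho\abs{\cdot}^t\times\tau\rtimes\omega$. It exists by the proof of Lemma~\ref{lem residue}, since only the roots $\varepsilon_l$ can give poles.

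\begin{lemma}\label{lem base}
We have $\D Y^0(\xi_0)\ne0$ for some $\xi_0$ that is spherical outside $S$.
\end{lemma}
\begin{proof}
Let $T$ be the space of Eisenstein series on $\GL_{m+2n}(\A)$ attached to $\rho\abs{\cdot}^{1/2}\times\tau$. They are holomorphic at this point. Their Whittaker coefficient is factorizable, and it is non-zero on the vectors that are spherical outside $S$ \cite{Sh1}. Let $\Phi_u$ be a holomorphic section of $T\abs{\det}^u\rtimes\omega$. Then $u^qE(\Phi_u)$ is holomorphic at $u=0$, and its value there is of the form $Y^0(\xi_0)$. For $\beta\in\sigma_0$ consider the Rankin--Selberg integral \cite{GRS,ACS}
\[
\mathcal Z(u)=\int_{[G(W_0)]}\D E(\Phi_u)(h)\overline{\beta(h)}\,dh.
\]

Let $U$ be the unipotent group of $\D$. At the places in $S$ we take $\Phi_u$ supported in the open orbit of $U\,G(W_0)$, so that no other orbit contributes. That orbit is represented by $\V_{<0}\oplus L_0$, where $L_0$ is a maximal isotropic subspace of $C_0\perp W_0$ not contained in $W_0$. Put $A=L_0\cap W_0$. The stabilizer of $L_0$ in $G(W_0)$ maps onto the mirabolic subgroup of $\GL(L_0)$ with Levi part $\GL(A)$. The integral of $\beta$ over the unipotent part of the kernel is a cuspidal function on this mirabolic subgroup. Its Whittaker expansion gives the usual Euler product for $\mathcal Z(u)$. Thus the unfolding does not require $T$ to be cuspidal.

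The unramified factors are computed in \cite{Ka,ACS}. For $\operatorname{Re}u\gg0$ we obtain
\[
\mathcal Z(u)=\frac{L^S(u+1,\rho\times\rho^\vee)\,L^S(u+\frac12,\tau\times\rho^\vee)}{L^S(2u+1,T,\Sym^2\otimes\omega^{-1})}\prod_{v\in S}\mathcal Z_v(u).
\]

For $v\in S$ we build the section from a Whittaker function $W_T$ of $T_v$ and a compactly supported test function on $U\,G(W_0)$. Then $\mathcal Z_v(u)$ is an average, over $h$ in a compact set, of integrals
\[
\int W_T(\operatorname{diag}(a,1))\,\overline{W_\beta(ah)}\,\abs{\det a}^{u+u_0}\,da.
\]
These are taken over $\GL(A)$ modulo its maximal unipotent subgroup, and $u_0$ is a constant. The Whittaker model of $T_v$ contains an irreducible generic representation. Its restrictions to the mirabolic subgroup include every smooth equivariant function that is compactly supported modulo the maximal unipotent subgroup \cite{BZ,Ja,Ke}. We may therefore choose the data so that $\mathcal Z_v$ is entire and $\mathcal Z_v(0)\ne0$.

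At $u=0$ the denominator is
\[
L^S(2,\rho,\Sym^2\otimes\omega^{-1})\,L^S(\tfrac32,\rho\times\tau^\vee)\,L^S(1,\tau,\Sym^2\otimes\omega^{-1}),
\]
which is finite. By \eqref{eq hyp}, the numerator has a pole of order $q$. Hence $u^q\mathcal Z(u)$ does not vanish at $0$.
\end{proof}

\begin{lemma}\label{lem constant}
The map $\D\circ\W_1\circ\dots\circ\W_N$ is non-zero on $\Y$.
\end{lemma}
\begin{proof}
Let $P$ be the parabolic subgroup with Levi subgroup $\GL_{2n}^N\times G(\V^{(0)})$. The map factors through the component of the constant term along $P$ with exponents $(-N,\dots,-1)$. A word contributes to this component only if its first $p$ letters have exponent $-N$, its next $p$ letters have exponent $-N+1$, and so on. Thus the component comes from a single term in the formula for the constant term along $P$. This is the term of the long intertwining operator $M(w_P)$ of $P$.

For $v\in S$ take a section supported in the open Bruhat cell of $P$. Choose it to be a test function on the unipotent radical times a vector in the inducing representation. The value at the identity of its image under $M_v(w_P)$ is then entire, and it may be any prescribed vector. The places outside $S$ contribute the Gindikin--Karpelevich factor
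\begin{multline*}
\prod_{b>b'}c_\tau(s_b-s_{b'})c_\tau(s_b+s_{b'})\\
\times\prod_bc_\tau(s_b)^2\,c_\rho(s_b-t)\,c_\rho(s_b+t)\,\frac{L^S(2s_b,\tau,\Sym^2\otimes\omega^{-1})}{L^S(2s_b+1,\tau,\Sym^2\otimes\omega^{-1})},
\end{multline*}
where $c_\eta(a)=L^S(a,\tau\times\eta^\vee)/L^S(a+1,\tau\times\eta^\vee)$. The factor $c_\rho(s_1-t)$ is non-zero at $(s^0,\frac12)$ by \eqref{eq hyp}. All other arguments are at least $1$. So the product of this expression with $R(s)$ is holomorphic and non-zero at $(s^0,\frac12)$.

The unitary Eisenstein series attached to $\tau$ on $\GL_{2n}$ are generic. We may therefore choose $\xi$ so that $\W_1\cdots\W_NY(\xi)=Y^0(\xi_0)$, with $\xi_0$ as in Lemma~\ref{lem base}. By continuity, the map is also non-zero on some section that is finite under the maximal compact subgroup.
\end{proof}

\section{Cusp forms attached to the residual representations}\label{sec cusp}

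\subsection{Non-vanishing}
\begin{proposition}\label{prop nonzero}
There are a quadratic space $W$ of dimension $m$ and an imbedding of $W\otimes\Sy_n$ in $\V'$ such that $\B_{W,n}\ne0$ on $\D\Y$.
\end{proposition}
\begin{proof}
Let $\Y_N=\Y$ and $\Y_{b-1}=\W_b\Y_b$. Thus $\Y_b$ is a module of automorphic forms on $G(\V^{(b)})$. We show by induction on $b$ that $\F_f\ne0$ on $\Y_b$ for some $f$ of type
\[
[2\ell+1,(2n+1)^{\min(b,m)},1,\dots,1]
\]
whose first block is $C_0\otimes\Sy_\ell$. For $b=0$ this is Lemma~\ref{lem constant}. For $b>m$ the induction step is Proposition~\ref{prop raise}\eqref{part persist}.

Let $1\le b\le m$, and put $i=b-1$. The element $f_1$ given by the induction hypothesis has $m+4n(b-1)-(2n+1)i$ blocks of size one. In the notation of Proposition~\ref{prop raise},
\[
2n+\kappa=4nb+m-i\ne4nb.
\]
So $\Y_b$ has a non-zero coefficient of type $[2\ell+1,(2n+1)^b,2n-1,1,\dots,1]$. By two applications of Lemma~\ref{lem stages}(1), this coefficient is equivalent to $\B_{C_1,n-1}\circ\B_{C,n}\circ\D$, with $\dim C=b$ and $\dim C_1=1$. Hence $\B_{C,n}\circ\D\ne0$ on $\Y_b$. The same lemma completes the induction step. It also converts the case $b=N$ into the proposition.
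\end{proof}

\subsection{Cuspidality}
\begin{lemma}\label{lem GL}
Let $d=(2n+1)a$ with $1\le a\le n+1$. Let $f_1\in\mathfrak{gl}_d$ have type $[(2n+1)^a]$. Then $\F_{f_1}\circ\CT_d$ vanishes on $\X$ and on $\D\Y$.
\end{lemma}
\begin{proof}
Fix a good place $v$ at which $W_0$ splits. Apply Proposition~\ref{prop tower} to $\Y$, which is of type $(\ell,1)$. Take for $z\in\so(\V')$ the element defining $P_d$, and for $H$ the unipotent group of $\F_{f_1}$. The assertion for $\D\Y$ then reduces to the vanishing of $(\F_{f_1}\otimes\D)\circ\CT_d$ on $\Y$.

Restrict the constant terms of $\X$ or $\Y$ to the Levi subgroup $\GL_d\times G(\V_1)$. Decompose them according to the cuspidal support on $\GL_d$. By Lemma~\ref{lem residue}, each support that occurs consists of the letters in an initial segment of a word. We consider two cases.

\emph{The segment contains no $\rho_l$.} We show that $\F_{f_1}$ vanishes on this summand. Every letter in the segment has exponent at most $-N+d$. So the central exponent, counted as a sum over the $d$ diagonal coordinates, is at most $-d(N-d)$.

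At $v$, the local component of $\X$ or $\Y$ is a subquotient of $\prod_{i\le n}\chi_i\langle2N+1\rangle\rtimes x$. Here $x$ is a principal series with exponents in $[-1,1]$. By the geometric lemma \cite{BZ}, the $\GL_d$-constituents of its Jacquet module are subquotients of products of characters. Each long block supplies at most two of these characters, and $x$ supplies characters of $\GL_1$. If $x$ supplies any, the central exponent is at least
\[
-(d-1)(N+\tfrac12)-1>-d(N-d),
\]
by \eqref{eq N}. So only products of at most $2n$ characters occur in our summand. Let $\uu_1$ be the algebra of $\F_{f_1}$. Every $X\in f_1+\uu_1^\perp$ has $X^{2n}\ne0$, by comparison of degrees. The remark after Lemma~\ref{lem vanish} gives the vanishing.

\emph{The segment contains some $\rho_l$.} We show that $\D$ vanishes on the forms on $G(\V_1)$ that occur in this summand. Their cuspidal components are the remaining parts of words. Since $d<N$, these still begin with a negative exponent, so the forms are square integrable. By the Iwasawa decomposition they are generated at $v$ by spherical vectors. These vectors have parameter
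\[
\oplus_i\tau_{i,v}[2N_i+1]\oplus\tau_v\oplus\rho'_v[2],
\]
where $N_i\ge1$ and $\rho'$ is a proper partial sum of $\rho$.

As in Corollary~\ref{cor type}, the local representation is a sum of irreducible spherical ones. Each is a subquotient of a representation \eqref{eq I} with $x$ a character of $\SO_1$ or $\SO_3$. The number of general linear blocks is
\[
2n+\lfloor\tfrac12\dim\rho'\rfloor\le\ell-1.
\]
If $\D$ did not vanish, Lemma~\ref{lem vanish} would give an $X$ with $X^{2\ell-1}=0$. This contradicts \eqref{eq moments}.
\end{proof}

\begin{proposition}\label{prop cusp}
Let $(\M,c,\eta)$ be $(\X,2n+1,\tau)$ or $(\D\Y,m,\rho)$. Let $\B_{C,n}$ be any rectangular coefficient with $\dim C=c$. For $\phi\in\M$, the restriction of $\B_{C,n}\phi$ to $G(C)(\A)$ is cuspidal and rapidly decreasing. Every irreducible cuspidal representation that is not orthogonal to all of these functions has weak lift $\eta$.
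\end{proposition}
\begin{proof}
Let $A\subseteq C$ be a non-zero isotropic subspace, and let $z\in\so(C)$ define its stabilizer. By Corollary~\ref{cor type}, $\M$ is of type $(n,c)$. By Proposition~\ref{prop tower}, the constant term of $\B_{C,n}$ along the stabilizer of $A$ vanishes if $\F_\infty$ does. Now $\F_\infty$ factors through $\F_{f_1}\circ\CT_d$, where $\GL_d=\GL(A\otimes\Sy_n)$. It therefore vanishes by Lemma~\ref{lem GL}. Cuspidal functions of uniform moderate growth are rapidly decreasing \cite[I.2.12]{MW2}.

Suppose that $\sigma$ is not orthogonal to these functions. At a good place $v$ we obtain a non-zero $G(C)(F_v)$-map from $J(\M)$ to $\sigma_v$. By Corollary~\ref{cor type} and Proposition~\ref{prop jacquet}\eqref{part sat}, $\sigma_v$ is a subquotient of an unramified principal series with parameter $\eta_v$.
\end{proof}

\section{Non-vanishing of the period}\label{sec periods}
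Fix $W$ as in Proposition~\ref{prop nonzero}. By Proposition~\ref{prop cusp} there are an irreducible cuspidal representation $\sigma$ of $G(W)(\A)$ with weak lift $\rho$, and a form $\beta\in\sigma$, such that
\[
\Lambda(\phi)=\int_{[G(W)]}\B_{W,n}\phi(h)\overline{\beta(h)}\,dh
\]
is non-zero on $\D\Y$. The form $\Lambda$ is defined on every module on $G(\V')$. Put $\D'=\B_{C_0,\ell-m}$, so that $\D'\X$ is such a module.

\subsection{Taking the residue in stages}
\begin{proposition}\label{prop transfer}
The linear form $\Lambda$ is non-zero on $\D'\X$.
\end{proposition}
\begin{proof}
Assume that it vanishes on $\D'\X$. Put
\[
Y(\xi,t)=\lim_{s\to s^0}R(s)E(\xi;s,t).
\]
This is a meromorphic function of $t$. Joint holomorphy in Lemma~\ref{lem residue} gives
\[
Y(\xi)=\lim_{t\to1/2}(t-\tfrac12)^qY(\xi,t).
\]

Apply the functional equation that moves $\rho\abs{\cdot}^t$ to the first position in \eqref{eq induced}. The singularities of the corresponding intertwining operator lie on hyperplanes where some $s_b-t$ is constant. So it is holomorphic at $(s^0,t)$ for $t$ outside a discrete set. For such $t$ with $\operatorname{Re}t\gg0$, transitivity of Eisenstein series shows that $Y(\xi,t)$ is a convergent series
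\[
E(\Phi)(g)=\sum_{\gamma\in P_m(F)\bs G(\V)(F)}\Phi(\gamma g),\qquad\Phi\in\rho\abs{\cdot}^t\rtimes\X.
\]
The same holds for its right translates.

Fix a good place $v$ at which $W_0$ splits. Take $P_m$ to be the stabilizer of $\V_{-\ell}\oplus\dots\oplus\V_{-\ell+m-1}$, and let $U_1$ be the opposite unipotent radical. Suppose that $\Phi$ is supported at $v$ in the open orbit. Then only the rational points of that orbit contribute to $\D E(\Phi)$. For $g\in G(\V')(\A)$ we get
\begin{equation}\label{eq open}
\D E(\Phi)(g)=\int_{U_1(\A)}(\operatorname{Wh}\otimes\D')\Phi(gu)\,\psi_f^{-1}(u)\,du,
\end{equation}
where $\operatorname{Wh}$ is the Whittaker integral on $\GL_m$ and $f$ is the element defining $\D$. For fixed $u$, the integrand is a function of $g$ that lies in $\D'\X$. The integral of its absolute value has moderate growth in $g$. Hence $\Lambda(\D E(\Phi))=0$.

We remove the restriction on the support by using the Bernstein center of $\SO(\V')(F_v)$. For $y\in\mathbb C$ define a central element $\zz(y)$ as follows. On an unramified principal series it acts by the value at $y$ of the characteristic polynomial of the Satake parameter. On all other Bernstein components it is zero. If $\mu$ is unramified and $\varpi$ is a uniformizer, then $\zz(\mu(\varpi))$ annihilates every representation of the form $\mu\rtimes x$.

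Write $\rho_v=\mu_1\times\dots\times\mu_m$, and put
\[
\zz_t=\prod_{l=1}^m\zz\bigl(\mu_l(\varpi)\abs\varpi^{t+1/2}\bigr).
\]
By Lemma~\ref{lem boundary}, $\zz_t$ maps the twisted Jacquet module of $\rho\abs{\cdot}^t\rtimes\X$ at $v$ into the image of the sections supported in the open orbit. Consequently,
\[
\Lambda\bigl(\zz_t\,\D Y(\xi,t)\bigr)=0
\]
for the values of $t$ above. On the vectors fixed by a given compact open subgroup, $\zz_t$ acts through Hecke operators with coefficients that are polynomials in $\abs\varpi^t$. Eisenstein series have moderate growth locally uniformly in their parameters. So the left hand side is meromorphic in $t$, and we may take its leading coefficient at $\frac12$ under the integrals. The same applies to right translates. We conclude that $\Lambda$ vanishes on $\zz_{1/2}\D\Y$.

By Corollary~\ref{cor type}, $\zz_{1/2}$ acts on $\D\Y$ by a scalar. It is zero only if some $\mu_l\abs{\cdot}$ occurs in $\tau_v[2N]\oplus\rho_v$. The exponents of $\tau_v$ and $\rho_v$ lie in $(-\frac12,\frac12)$. So this would force $\mu_l=\chi\abs{\cdot}^{\pm1/2}$ for some character $\chi$ in $\tau_v$. By self-duality, $L(s,\tau_v\times\rho_v^\vee)$ would then have a pole at $\frac12$, contrary to \eqref{eq hyp}. Thus $\Lambda$ vanishes on $\D\Y$, which contradicts its choice.
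\end{proof}

\subsection{Proof of Theorem \ref{thm main}\eqref{part exist}}
By Proposition~\ref{prop transfer}, the coefficient $\B_{W,n}\circ\D'$ does not vanish against $\beta$ on $\X$. We claim that there is a space $V$ of dimension $2n+1$, with one of $V,W$ a hyperplane in the other, such that
\begin{equation}\label{eq final}
\int_{[H]}\B_{V,n}\phi(h)\overline{\beta'(h)}\,dh\ne0\qquad\text{for some }\phi\in\X,\ \beta'\in\sigma.
\end{equation}
Here $H$ is the smaller of $G(V)$ and $G(W)$.

Suppose that $m=2n$. Then $\ell-m=n$. By Lemma~\ref{lem stages}(1), $\B_{W,n}\circ\D'$ is $G(W)$-equivalent to $\B_{V,n}$ with $V=C_0\perp W$. This gives \eqref{eq final}.

Suppose that $m=2n+2$. Then $\ell-m=n-1$. By Lemma~\ref{lem stages}(2), $\B_{W,n}\circ\D'$ is $G(W)$-equivalent to $\F_{\uu^-,\tilde f}$. Here $\tilde f$ is the nilpotent element acting on $(C_0\otimes\Sy_{n-1})\perp(W\otimes\Sy_n)$. The omitted summand is isomorphic to $W$. Fourier expansion along it gives
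\[
\F_{\uu^-,\tilde f}=\sum_{w\in W(F)}\F_{\tilde\uu,\tilde f+f_w}.
\]
The element $f_w$ is the wedge of a highest vector of $C_0\otimes\Sy_{n-1}$ with the copy of $w$ in degree $-n$. It has degree $-1$.

The piece of degree $n$ is a copy of $W$. For $X\in\tilde f+f_w+\tilde\uu^\perp$, the form $(X^nu,X^nu')$ on this piece equals
\[
(u,u')+\delta\,(w,u)(w,u'),
\]
with a constant $\delta\in F^\times$. If this form is non-degenerate, then $\rank X^{2n}\ge2n+2$. Since $\X$ is of type $(n,2n+1)$, \eqref{eq rank} shows that only the vectors with $\delta(w,w)=-1$ contribute.

By Witt's theorem these vectors form one $G(W)(F)$-orbit. Fix such a vector $w$ and put $V=w^\perp$. Its stabilizer is $G(V)$. Unfolding the sum shows that $\F_{\tilde\uu,\tilde f+f_w}$ does not vanish against the restriction to $G(V)$ of some translate $\beta'$ of $\beta$.

The element $\tilde f+f_w$ preserves $V\otimes\Sy_n$ and acts on it in the standard way. The orthogonal complement is graded in degrees between $-n$ and $n$. By Lemma~\ref{lem stages}(1), the coefficient is $G(V)$-equivalent to one of the form $\F_{\uu',f'}\circ\B_{V,n}$. The outer integration is over a compact quotient of a group that commutes with $G(V)$. This gives \eqref{eq final}.

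By Proposition~\ref{prop cusp}, the restriction of $\B_{V,n}\phi$ to $G(V)(\A)$ is cuspidal, and it is rapidly decreasing together with its derivatives. Its expansion in irreducible cuspidal representations therefore converges uniformly. By \eqref{eq final}, one of these representations $\pi$ has a non-zero period with $\sigma$. By the same proposition, $\pi$ has weak lift $\tau$. \qed

\subsection{Proof of Theorem \ref{thm main}\eqref{part conv}}\label{ss converse}
We follow \cite{JZ,Y2}. Let $\pi_1$ and $\pi_2$ be the members of the pair on the larger and the smaller group, with weak lifts $\eta_1$ and $\eta_2$. Let $a$ be the number of cuspidal summands of $\eta_2$, and let $d$ be its degree. Put $r_2=\Sym^2\otimes\omega^{-1}$ if $\eta_2=\rho$, and $r_2=\wedge^2\otimes\omega^{-1}$ if $\eta_2=\tau$. Let $S$ be any sufficiently large finite set of places.

Consider the Eisenstein series attached to $\eta_2\abs{\cdot}^t\rtimes\pi_1$. Pair its Bessel coefficient of type $[2d+1,1,\dots,1]$ with $\pi_2$. For sections supported in the open orbit at the places in $S$, the pairing unfolds as in \eqref{eq open} to an integral of the period over $U_1(\A)$. The contribution of $S$ can be made a non-zero constant. By uniqueness of local Bessel functionals \cite{Y1} and the unramified computation in \cite[Theorem 1.1]{Y2}, the other places contribute a non-zero multiple of
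\[
\frac{L^S(t+\frac12,\eta_2\times\eta_2^\vee)}{L^S(t+1,\eta_2\times\eta_1^\vee)\,L^S(2t+1,\eta_2,r_2)}.
\]
Hence the Eisenstein series has a pole of order at least $a$ at $t=\frac12$.

As in Lemma~\ref{lem residue}, the rank one operators on general linear groups are holomorphic there. The operator for $\eta\abs{\cdot}^t\rtimes\pi_1$, with $\eta$ a summand of $\eta_2$, has at most a simple pole. So each of these $a$ operators has a pole on sections that are spherical outside $S$. On such sections it is the product of
\[
\frac{L^S(t,\eta\times\eta_1^\vee)\,L^S(2t,\eta,r_2)}{L^S(t+1,\eta\times\eta_1^\vee)\,L^S(2t+1,\eta,r_2)}
\]
with the local operators at the places in $S$. The local integrals converge at $t=\frac12$, because $\pi_1$ is tempered and the exponents of $\eta_v$ lie in $(-\frac12,\frac12)$. The function $L^S(2t,\eta,r_2)$ has only a simple pole. It follows that $L^S(\frac12,\eta\times\eta_1^\vee)\ne0$ for every summand $\eta$. This proves \eqref{eq hyp} for large $S$, and hence for all $S$. \qed

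\end{document}
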